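\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\mb}[1]{{\mathbf #1}}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\trel}{t_{\rm rel}}
\newcommand{\thit}{t_{\rm hit}}
\newcommand{\tmix}{t_{\rm mix}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\med}{med}

\begin{document}

\title{Trap models in the ergodic time scale: necessary and sufficient conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G_N$ be an arbitrary sequence of finite connected graphs, possibly random, whose vertices carry i.i.d.\ depths in the domain of attraction of an $\alpha$-stable law, $0<\alpha<1$. We prove that the trap model on $G_N$ converges in the ergodic time scale if and only if the effective resistances between randomly sampled vertices converge to a finite, nondegenerate limit. The limit process is then a $K$-process if and only if the resistance between macroscopic sets is negligible. On vertex-transitive graphs of any degree, the $K$-process appears exactly when the relaxation time is of smaller order than the mean hitting time. Unless the graphs are dense, the other limits form a one-parameter family which joins the $K$-process to the Fontes--Isopi--Newman diffusion on the circle. We also prove convergence to the $K$-process on the giant cluster of supercritical percolation on the torus in every dimension $d\ge2$, a problem left open by Jara, Landim and Teixeira.
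\end{abstract}

\maketitle

\section{Introduction}
\label{sec1}

A trap model is a random walk on a graph which is held at each vertex for a time proportional to a random depth. Bouchaud \cite{Bo} proposed it as a simple model of glassy dynamics. When the depths have heavy tails, a few deep traps carry almost all the stationary measure. The ergodic time scale is the time needed to travel from one of them to another.

Two kinds of limit are known in this scale. In dimension one, Fontes, Isopi and Newman \cite{FIN} found a singular diffusion. Croydon, Hambly and Kumagai \cite{CHK} and Noda \cite{No} extended this to graphs whose resistance metrics converge, in the Gromov--Hausdorff sense, to a boundedly compact space. Examples are critical trees, critical Erd\H os--R\'enyi graphs and the Sierpinski gasket.

On the complete graph, Fontes and Mathieu \cite{FM} found instead the $K$-process, which retains nothing of the geometry. It was later obtained on the hypercube \cite{FL} and on the torus \cite{JLT0}, and a spatial variant appears in \cite{CGL} for correlated depths. The most general result we know is that of Jara, Landim and Teixeira \cite{JLT}. They assume tightness of the stationary measure, a volume bound on balls, and a bound on the probability of hitting a typical vertex before mixing. They also assume either a form of transitivity, or asymptotic independence and a second moment bound for the degrees and escape probabilities. These conditions are sufficient but not necessary.

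In this article we give necessary and sufficient conditions, valid for all graphs. Let $G_N=(V_N,E_N)$ be finite, connected, simple graphs, possibly random, such that $n=|V_N|\to\infty$ in probability. Given $G_N$, let $\{W_x:x\in V_N\}$ be i.i.d.\ positive random variables with a fixed tail
\[
\bar F(t)\;=\;\bb P[W_x>t]
\]
which is regularly varying at infinity with index $-\alpha$, $0<\alpha<1$. The trap model $X^N_t$ is the Markov chain on $V_N$ which jumps from $x$ to each of its neighbors at rate $1/(\deg(x)W_x)$.

Theorem \ref{t1} says that $X^N$ has a scaling limit if and only if the resistances between sampled vertices have one. Nothing is assumed on the degrees, on the geometry or on the mixing time. Theorem \ref{t2} identifies when this limit is a $K$-process. Theorem \ref{t3} describes all limits on transitive graphs, and Theorem \ref{t4} settles the case of percolation on the torus. The two main theorems of \cite{JLT} are recovered in Section \ref{sec5}, without the second moment assumption.

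\medskip\noindent{\bf Heuristics.}
The walk $X^N$ is determined by the masses $\deg(x)W_x$ and by the effective resistances. Removing a set of small total mass changes the dynamics very little, however large the resistances in that set may be. The heaviest vertices form a random sample of the graph, so only the resistances within such a sample should matter.

The $K$-process corresponds to a star, $R(i,j)=\rho_i+\rho_j$, whose center stands for the bulk of the graph. Thus it should appear exactly when the bulk is electrically a single point. On a transitive graph this can fail only if some eigenfunctions carry a fixed fraction of the resistance. Symmetry makes these eigenfunctions behave like characters of a torus, and a torus has finite resistance only in dimension one.
\smallskip

Several of these ideas have antecedents. Traces and capacities are the basis of \cite{BL,JLT}. The principle that resistance and measure determine the limit process is developed in \cite{ALW,Cr,CHK,No}, following Kigami \cite{Ki}. Those works obtain convergence in the Skorohod topology, which is stronger than ours, under compactness assumptions which exclude an infinite star. For trees of bounded diameter, \cite{ALW} also derives convergence of finite-dimensional distributions from the convergence of sampled distances. Our condition \eqref{K1} is a concentration property in the spirit of \cite{GM}.

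The condition $\trel=o(\thit)$ goes back to Aldous \cite{Al}. Hermon \cite{He} announces joint work with Benjamini, Tessera and Tointon showing that transitive graphs of fixed degree whose mixing and hitting times are comparable converge to a circle in the Gromov--Hausdorff sense. We do not use this statement. We need the limits of the resistances, for unbounded degrees as well. The use of Jordan's theorem to produce tori from finite homogeneous spaces is inspired by \cite{BFT,Ge}.

Some questions remain open. For dense transitive graphs we find the form of all limits, but we do not determine exactly which parameters occur. For Sierpinski carpets and invasion percolation, also listed in \cite{JLT}, Theorem \ref{t1} reduces the problem to the convergence of resistances, which we do not study.

\smallskip
The results are stated in Section \ref{sec2}. In Section \ref{sec3} we show that a reversible chain depends continuously on its masses and resistances. We apply this to trap models in Section \ref{sec4} and characterize the $K$-process in Section \ref{sec5}. Transitive graphs are treated in Section \ref{sec6} and percolation in Section \ref{sec7}.

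\section{Notation and results}
\label{sec2}

A network is a finite set with symmetric conductances $c(x,y)\ge0$. A graph is viewed as a network with unit conductances. The energy, the Laplacian and the effective resistance are
\begin{gather*}
\mc E(f)=\sum_{\{x,y\}}c(x,y)[f(x)-f(y)]^2\;,\qquad
(Lf)(x)=\sum_y c(x,y)[f(x)-f(y)]\;,\\
R(A,B)^{-1}=\min\{\mc E(f): f=1\text{ on }A,\ f=0\text{ on }B\}\;,
\end{gather*}
with $R(A,B)=0$ if $A\cap B\ne\varnothing$. The minimizer, called the equilibrium potential, takes values in $[0,1]$. We write $R_N$ for the resistance of $G_N$, and refer to \cite{Ki,LP} for standard facts on networks. A \emph{resistance metric} on $\bb N$ is a function whose restriction to each finite set is the effective resistance of a connected network on that set.

\smallskip\noindent{\bf Deep traps.}
Let
\begin{equation}\label{amu}
a_N=\inf\Big\{a>0:\sum_{x}\bar F\Big(\frac a{\deg(x)}\Big)\le1\Big\}\;,\qquad
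\mu_N(x)=\frac{\bar F(a_N/\deg(x))}{\sum_y\bar F(a_N/\deg(y))}\;\cdot
\end{equation}
On a regular graph $\mu_N$ is uniform. If the degrees are bounded, or if $\bar F(t)\sim Ct^{-\alpha}$, it is asymptotically proportional to $\deg(x)^\alpha$. We also set $b_n=\inf\{b>0:n\bar F(b)\le1\}$.

Enumerate the vertices as $x_1,x_2,\dots$ in decreasing order of stationary mass $\deg(x)W_x$. The ranking by depth used in \cite{JLT} is the same on regular graphs, and is treated in general in Proposition \ref{pJLT}. Set
\[
m^N_i=\deg(x_i)W_{x_i}/a_N\quad(i\le n)\;,\qquad m^N_i=0\quad(i>n)\;.
\]
We shall see that $m^N$ always converges in law to the decreasing sequence $m$ of the points of a Poisson process on $(0,\infty)$ with intensity $\alpha u^{-1-\alpha}du$.

Let $r_N>0$ be a function of $G_N$, and write the time scale as $\beta_N=a_Nr_N$. Let $Y^N_t$ be the label $i$ of the vertex $X^N_{\beta_Nt}$. Denote by $p^N_t(i,j)$ its transition function given the environment, and by $\mb P^N_k$ its law when started from $k$. Finally, given $G_N$, let $y_1,y_2,\dots$ be independent with law $\mu_N$, and set
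\[
\mb R^N(i,j)\;=\;R_N(y_i,y_j)/r_N\;.
\]
The array $\mb R^N$ does not involve the depths.

\smallskip\noindent{\bf Limit processes.}
A transition function $p$ on $\bb N$ is \emph{ergodic} if $p_t(i,i)\to1$ as $t\downarrow0$, and $p_t(i,j)\to\nu(j)$ as $t\uparrow\infty$ for a strictly positive probability measure $\nu$.

Let $m$ be a positive summable sequence and $R$ a resistance metric on $\bb N$. Let $c_M$ be the conductances on $\{1,\dots,M\}$ which realize $R$. We prove in Section \ref{sec3} that the chains with rates $c_M(i,j)/m_i$ converge to a chain with an ergodic transition function. We call it the \emph{$(m,R)$-chain}.

Let $Z,u$ be positive sequences with $\sum Z_iu_i<\infty$ and $\sum u_i=\infty$. The $K$-process with parameter $(Z,u)$ is the limit, as $M\to\infty$, of the chain on $\{1,\dots,M\}$ which stays at $i$ for an exponential time of mean $Z_i$ and then moves to $j$ with probability $u_j/\sum_{l\le M}u_l$; see \cite{FM} and \cite[Section 7]{JLT}. This finite chain has masses $Z_iu_i$ and conductances $u_iu_j/\sum_{l\le M}u_l$. By the star--mesh transformation, the $K$-process is therefore the $(m,R)$-chain with
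\begin{equation}\label{star}
m_i=Z_iu_i\;,\qquad R(i,j)=u_i^{-1}+u_j^{-1}\quad(i\ne j)\;.
\end{equation}

\smallskip\noindent{\bf Topology.}
Let $\mf M$ be the space of measurable paths $\omega:\bb R_+\to\bb N$, identified when they agree almost everywhere. It is a Polish space for the distance
\[
\mf d(\omega,\omega')=\int_0^\infty e^{-t}\,\mb 1\{\omega_t\ne\omega'_t\}\,dt\;.
\]
On integer-valued paths, convergence for $\mf d$ is the same as convergence for all the distances $d_T$ of \cite{JLT}.

We say that the trap model \emph{converges in the scale $\beta_N$} if, for some starting label $k$, the pair $(m^N,Y^N)$ converges in law in $\ell^1\times\mf M$ to a pair $(m,Y)$ of the following kind: given $m$ and possibly further random parameters, $Y$ is a Markov chain started from $k$ with an ergodic transition function. The last requirement excludes degenerate limits, such as a frozen path.

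\smallskip\noindent{\bf Main results.}
In the first statement $p^N$ carries the topology of pointwise convergence over $i,j$ and rational $t>0$.

\begin{theorem}\label{t1}
Let $G_N$ and $r_N$ be arbitrary.
\begin{itemize}
\item[(a)] The pair $(m^N,p^N)$ converges in law if and only if $\mb R^N$ converges in law in $[0,\infty]^{\bb N\times\bb N}$. In particular, it always converges along subsequences.
\item[(b)] The trap model converges in the scale $a_Nr_N$ if and only if $\mb R^N$ converges in law to an array $R$ such that a.s.\ $0<R(i,j)<\infty$ for all $i\ne j$.
\end{itemize}
In case {\rm (b)}, $R$ is a resistance metric and the limit is the $(m,R)$-chain, with $m$ and $R$ independent. Moreover, the quenched laws $(\mb P^N_k)_{k\ge1}$ converge in distribution, jointly with $m^N$, to the laws of this chain.
\end{theorem}

Every exchangeable random resistance metric occurs as a limit; see Remark \ref{rall}. To single out the $K$-process, let
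\[
\Theta_N(\epsilon)=\max\{R_N(A,B):\mu_N(A)\ge\epsilon,\ \mu_N(B)\ge\epsilon\}\;,\qquad
\rho_N(x)=\max\{R_N(x,A):\mu_N(A)\ge1/2\}\;.
\]

\begin{theorem}\label{t2}
The trap model converges in the scale $a_Nr_N$ to a $K$-process, with possibly random parameters, if and only if
\begin{gather}
\Theta_N(\epsilon)/r_N\to0\ \text{ in probability, for every }\epsilon\in(0,1/2]\;,\label{K1}\tag{\bf K1}\\
(\rho_N(y_i)/r_N)_{i\ge1}\ \text{ converges in law to a sequence $(\rho_i)_{i\ge1}$ with values in }(0,\infty)\;.\label{K2}\tag{\bf K2}
\end{gather}
One may then take $Z_i=m_i\rho_i$ and $u_i=1/\rho_i$, with $m$ and $\rho$ independent.
\end{theorem}

Suppose now that $G_N$ is deterministic and vertex-transitive, of degree $\Delta=\Delta_N$. Let $0=\lambda_0<\lambda_1\le\dots\le\lambda_{n-1}$ be the eigenvalues of $L$. The relaxation time of the simple random walk and its mean hitting time of a uniform vertex are
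\[
\trel=\Delta/\lambda_1\;,\qquad\thit=\sum_{k\ge1}\Delta/\lambda_k\;.
\]

\begin{theorem}\label{t3}
Let $G_N$ be vertex-transitive, and let $\beta_N=b_n\thit/n$.
\begin{itemize}
\item[(a)] The trap model converges to a $K$-process in some time scale if and only if $\trel/\thit\to0$. In this case it converges in the scale $\beta_N$ to the $K$-process with parameter $(m,1)$.
\item[(b)] Assume that $n/\Delta\to\infty$. Then $\limsup\trel/\thit\le3/\pi^2$, and the trap model converges in the scale $\beta_N$ if and only if $\trel/\thit$ converges. If this ratio tends to $3\kappa/\pi^2$, the limit is the $(m,R)$-chain with
\begin{equation}\label{circle}
R(i,j)=2(1-\kappa)+12\,\kappa\,|U_i-U_j|\,(1-|U_i-U_j|)\;,\quad i\ne j\;,
\end{equation}
where the $U_i$ are i.i.d.\ uniform on $[0,1]$. Every $\kappa\in[0,1]$ occurs.
\item[(c)] Assume that $n/\Delta$ is bounded. Every subsequence has a further subsequence along which the trap model converges in the scale $\beta_N$, with
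\[
R(i,j)=2(1-\kappa)+R_H(U_i,U_j)\;,\quad i\ne j\;.
\]
Here $0\le\kappa<1$, $R_H$ is the resistance of a finite, connected, transitive network $H$, possibly reduced to a point, and the $U_i$ are i.i.d.\ uniform on $H$.
\end{itemize}
\end{theorem}

Formula \eqref{circle} describes a circle of total resistance $12\kappa$, to which the $i$-th trap is attached at $U_i$ by a resistor $1-\kappa$. For $\kappa=0$ the chain is the $K$-process. For $\kappa=1$ it is the circle version of the diffusion of \cite{FIN}. The bounds \eqref{sigma} and \eqref{gap} below show that the condition in (a) holds whenever $\Delta\diam(G_N)^2=o(n)$.

Consider finally bond percolation with $p>p_c(\bb Z^d)$. Let $\mc C$ be the infinite cluster in $\bb Z^d$, and let $\bb P_0=\bb P[\,\cdot\,|\,0\in\mc C]$.

\begin{theorem}\label{t4}
Let $d\ge2$ and $p>p_c(\bb Z^d)$, and let $G_N$ be the largest open cluster of $(\bb Z/N\bb Z)^d$. The trap model converges in the scale $a_Nr_N$ to the $K$-process with $Z_i=m_i\rho_i$ and $u_i=1/\rho_i$, where $r_N$ and $\rho$ are as follows.
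\begin{itemize}
\item[(a)] If $d\ge3$, then $r_N=1$ and the $\rho_i$ are i.i.d. Their law is that of the resistance from $0$ to infinity in $\mc C$, under $\bb P_0$ biased by $\deg(0)^\alpha$.
\item[(b)] If $d=2$, then $r_N=\log N$ and all $\rho_i$ are equal to $2c$, where $c=c(2,p)>0$ is the constant in \eqref{llt}.
\end{itemize}
\end{theorem}

\section{Chains and resistances}
\label{sec3}

This section is deterministic. For each $N$ we are given a connected network on $\{1,\dots,n_N\}$, with conductances $c^N$ and resistance $R^N$, and masses $m^N_i>0$. Let $p^N$ and $\mb P^N_k$ be the transition function and the laws of the chain with rates $c^N(i,j)/m^N_i$. We extend $m^N$ by zero, and assume that
\begin{equation}\label{hyp}
m^N\to m\ \text{ in }\ell^1\;,\qquad m_i>0\;,\qquad R^N(i,j)\to R(i,j)\in[0,\infty]\qquad\text{for all }i,j\;.
\end{equation}
By the triangle inequality, the classes $C_i=\{j:R(i,j)<\infty\}$ form a partition of $\bb N$.

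\begin{proposition}\label{p1}
Under \eqref{hyp}, $p^N_t(i,j)$ converges for all $t>0$. The limit $p_t(i,j)$ is a semigroup of stochastic matrices, continuous in $t>0$ and reversible with respect to $m$. It is a measurable function of $(m,R)$. Furthermore:
\begin{itemize}
\item[(a)] With $g_\lambda(i,j)=m_j^{-1}\int_0^\infty e^{-\lambda t}p_t(i,j)\,dt$,
\[
R(i,j)=\lim_{\lambda\downarrow0}\,[\,g_\lambda(i,i)+g_\lambda(j,j)-2g_\lambda(i,j)\,]\;.
\]
\item[(b)] As $t\uparrow\infty$, $p_t(i,j)\to\pi(i,j):=m_j\mb 1\{j\in C_i\}/m(C_i)$.
\item[(c)] As $t\downarrow0$, $p_t(i,i)\to1$ if and only if $R(i,j)>0$ for all $j\ne i$.
\end{itemize}
\end{proposition}

\begin{proof}
We identify a function with the corresponding diagonal matrix. The resolvent density of the $N$-th chain is $g^N_\lambda=(L_N+\lambda m^N)^{-1}$.

\smallskip\noindent\emph{Step 1: removing the light vertices.}
Fix a finite nonempty set $A$, and let $g^{N,A}_\lambda=(L_N+\lambda m^N\mb 1_A)^{-1}$. Both kernels are symmetric and nonnegative. Since $L_N$ annihilates constants, for every $l$,
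\[
\lambda\sum_jg^N_\lambda(l,j)\,m^N_j\;=\;1\;=\;\lambda\sum_{j\in A}g^{N,A}_\lambda(l,j)\,m^N_j\;.
\]
Hence, for $j\in A$, both kernels are at most $1/(\lambda m^N_j)$ at $(l,j)$. The resolvent identity gives, for $i,j\in A$,
\begin{equation}\label{trunc}
0\le g^{N,A}_\lambda(i,j)-g^N_\lambda(i,j)=\lambda\sum_{l\notin A}g^N_\lambda(i,l)\,m^N_l\,g^{N,A}_\lambda(l,j)\le\frac{m^N(A^c)}{\lambda\,m^N_im^N_j}\;\cdot
\end{equation}
No resistance enters this bound.

\smallskip\noindent\emph{Step 2: the trace on $A$.}
The restriction of $g^{N,A}_\lambda$ to $A\times A$ is $(L_{N,A}+\lambda m^N)^{-1}$, where $L_{N,A}$ is the Schur complement of $L_N$. This complement is the Laplacian of a network $c^N_A$ on $A$ with the same resistances, and $c^N_A(i,j)\le1/R^N(i,j)$. So the conductances between distinct classes tend to $0$.

Delete these conductances. This changes the inverse by $o(1)$, because both inverses have norm at most $1/(\lambda\min_Am^N)$. It also changes each $1/R^N(i,j)$ by $o(1)$, because equilibrium potentials lie in $[0,1]$. We are thus reduced to a connected network on a single class $C\subset A$, whose resistances converge to finite limits.

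For such a network, with masses $m$ and resistance $R$, let $\nu=m/m(C)$ and
\[
\Gamma(i,j)=-\frac12\sum_{k,l\in C}(\delta_{ik}-\nu_k)(\delta_{jl}-\nu_l)R(k,l)\;.
\]
Take a basis $\phi_k$, orthonormal in $\ell^2(m)$, with $L\phi_k=s_km\phi_k$ and $s_0=0$. Since $R(i,j)=\sum_{k\ge1}[\phi_k(i)-\phi_k(j)]^2/s_k$, we have $\Gamma(i,j)=\sum_{k\ge1}\phi_k(i)\phi_k(j)/s_k$. Therefore
\[
(L+\lambda m)^{-1}(i,j)=\frac1{\lambda m(C)}+\big[(I+\lambda\Gamma m)^{-1}\Gamma\big](i,j)\;.
\]
The right side is continuous in $(m,R)$ as long as $\Gamma$ is positive semidefinite, and this property is preserved in the limit. Hence $g^{N,A}_\lambda$ converges on $A\times A$. By \eqref{trunc}, $g^N_\lambda(i,j)$ converges as well, to a measurable function of $(m,R)$.

\smallskip\noindent\emph{Step 3: the semigroup.}
By the spectral theorem, $p^N_t(i,j)=m^N_j\int e^{-st}\sigma^N_{ij}(ds)$, where $\sigma^N_{ij}$ is a signed measure on $[0,\infty)$ of total variation at most $(m^N_im^N_j)^{-1/2}$. Also $g^N_\lambda(i,j)=\int(s+\lambda)^{-1}\sigma^N_{ij}(ds)$. By Step 2, all vague limit points of $\sigma^N_{ij}$ have the same Stieltjes transform, so they coincide. Thus $p^N_t(i,j)$ converges for $t>0$. The limit is continuous in $t$, it has a limit $\pi(i,j)$ as $t\uparrow\infty$, and $g^N_\lambda\to g_\lambda$. By reversibility,
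\begin{equation}\label{tail}
p^N_t(i,j)\le m^N_j/m^N_i\;.
\end{equation}
Consequently $p_t$ and $\pi$ are stochastic, and the Chapman--Kolmogorov equations pass to the limit.

\smallskip\noindent\emph{Step 4: the three properties.}
We have
\[
g^N_\lambda(i,i)+g^N_\lambda(j,j)-2g^N_\lambda(i,j)=\max_f\frac{[f(i)-f(j)]^2}{\mc E(f)+\lambda\sum_lm^N_lf(l)^2}\;\cdot
\]
This is at most $R^N(i,j)$. Testing with the equilibrium potential shows that it is at least $[R^N(i,j)^{-1}+\lambda m^N(\bb N)]^{-1}$. Letting $N\to\infty$ and then $\lambda\downarrow0$ proves (a). The strong Markov property gives $g^N_\lambda(i,j)\le g^N_\lambda(j,j)$, so by symmetry we also obtain
\begin{equation}\label{lip}
0\le g_\lambda(i,i)-g_\lambda(i,j)\le R(i,j)\;.
\end{equation}
Started from $i$, the time spent at $i$ before hitting $j$ is exponential with mean $m^N_iR^N(i,j)$. Hence
\begin{equation}\label{esc}
p_t(i,j)\le\frac t{m_iR(i,j)}\;,\quad j\ne i\;.
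\end{equation}

By \eqref{esc}, $\pi(i,j)=0$ if $j\notin C_i$. If $j\in C_i$, multiply \eqref{lip} by $\lambda$ and let $\lambda\downarrow0$ to get $\pi(i,j)/m_j=\pi(i,i)/m_i$. Since $\pi$ is stochastic, (b) follows.

If $R(i,j)>0$ for all $j\ne i$, then \eqref{tail} and \eqref{esc} give $p_t(i,i)\to1$. If $R(i,j)=0$ for some $j\ne i$, then \eqref{lip} gives $p_t(i,i)/m_i=p_t(i,j)/m_j$ for all $t$, so that $p_t(i,i)\le m_i/(m_i+m_j)$. This proves (c).
\end{proof}

\begin{proposition}\label{p2}
Assume \eqref{hyp}, and that $0<R(i,j)<\infty$ for $i\ne j$. Then $R$ is a resistance metric and $p$ is ergodic. For each $k$, $\mb P^N_k$ converges weakly on $\mf M$ to the law of the chain with transition function $p$ started from $k$.
\end{proposition}

\begin{proof}
The conductances $c^N_A(i,j)\le1/R^N(i,j)$ are bounded, and any limit point is a network on $A$ with resistance $R$. So $R$ is a resistance metric. Ergodicity follows from Proposition \ref{p1}(b) and (c).

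For $h>0$ and a process $Y$, let $Y^{(h)}_t=Y_{h\lfloor t/h\rfloor}$. The function $t\mapsto p^N_t(i,i)$ is nonincreasing by Step 3. Together with \eqref{tail}, this gives
\[
\mb E^N_k\big[\mf d(Y,Y^{(h)})\big]\le\frac1{m^N_k}\sum_im^N_i\,[1-p^N_h(i,i)]\;.
\]
The right side vanishes as $N\to\infty$ and then $h\downarrow0$. The same estimate holds for the chain with transition function $p$, which is stochastically continuous and thus has a measurable version. For fixed $h$, the laws of $Y^{(h)}$ converge because the finite-dimensional distributions do. The result follows.
\end{proof}

Applying this to the networks $c_M$ justifies the definition of the $(m,R)$-chain.

\section{Scaling limits of trap models}
\label{sec4}

To prove Theorem \ref{t1} we first locate the deep traps. The next lemma requires no assumption on the degrees, because a simple graph has degrees smaller than $n$, while $b_n$ is much larger than $n$.

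\begin{lemma}\label{lP}
One can construct the sample $(y_i)$ and the Poisson sequence $m$ on the same space as the environment, with $m$ independent of $(G_N,(y_i))$, in such a way that $\|m^N-m\|_1\to0$ in probability and $\bb P[x_i=y_i]\to1$ for every $i$.
\end{lemma}

\begin{proof}
Condition on $G_N$. All estimates below are uniform over graphs with $n$ vertices, as $n\to\infty$. Let $t_x=a_N/\deg(x)$. Since $a_N\ge b_n=n^{1/\alpha+o(1)}$, we have $\min_xt_x\ge b_n/n\to\infty$. Therefore, for each $u>0$,
\[
\bar F(ut_x)=(1+o(1))\,u^{-\alpha}\bar F(t_x)\quad\text{uniformly in }x\;.
\]
By the definition of $a_N$, it follows that $\sum_x\bar F(t_x)\to1$. In particular $\max_x\mu_N(x)\to0$. Let $\xi_x=W_x/t_x$. The last display and Karamata's theorem give, uniformly in $x$,
\begin{equation}\label{kar}
\bb P[\xi_x>u]\sim u^{-\alpha}\mu_N(x)\;,\qquad
\bb E[\xi_x;\,\xi_x\le\epsilon]\sim\frac{\alpha\,\epsilon^{1-\alpha}}{1-\alpha}\,\mu_N(x)\;.
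\end{equation}

Let $(y_i,m_i)$ be the points of a Poisson process on $V_N\times(0,\infty)$ with intensity $\mu_N\otimes\alpha u^{-1-\alpha}du$, ranked by the second coordinate. The $y_i$ are i.i.d.\ with law $\mu_N$ and independent of $m$.

Fix $\epsilon>0$ and a finite partition of $(\epsilon,\infty)$ into intervals. For a given $x$, compare the indicators that $\xi_x$ lies in these intervals with the numbers of Poisson points above $x$ in the same intervals. By \eqref{kar}, the two vectors are at total variation distance $o(\mu_N(x))$. By independence over $x$, all these vectors can be made to coincide with probability $1-o(1)$.

Now let $\epsilon$ and the mesh of the partition tend to $0$ slowly. Since the $m_i$ are a.s.\ distinct, we get $\bb P[x_i=y_i]\to1$ and $m^N_i\to m_i$ in probability. The second estimate in \eqref{kar} upgrades this to convergence in $\ell^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
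The process $Y^N$ is the chain with masses $m^N$ and resistances $\tilde R^N(i,j)=R_N(x_i,x_j)/r_N$. Suppose that $\mb R^N$ converges in law to $R$ in the compact space $[0,\infty]^{\bb N\times\bb N}$. By Lemma \ref{lP}, $(m^N,\tilde R^N)$ converges in law to $(m,R)$, with $m$ and $R$ independent. By Skorohod's representation theorem we may assume that \eqref{hyp} holds almost surely. Propositions \ref{p1} and \ref{p2} then give the ``if'' parts of (a) and (b), and the last assertions of the theorem.

For the converses, let $R$ be the limit in law of $\mb R^N$ along some subsequence, and let $p$ be the semigroup associated with $(m,R)$. By compactness, it suffices to show that the law of $R$ does not depend on the subsequence and, in case (b), that $R$ is positive and finite off the diagonal. In case (a), the law of $(m,p)$ is prescribed, and $R$ is a function of $(m,p)$ by Proposition \ref{p1}(a).

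In case (b), let $\tilde p$ be the random ergodic transition function of the limit $Y$, and let $\tilde\nu$ be its stationary measure. For $i,j\in\bb N$, rational $h>0$ and $T>0$, the functional
\[
\Phi_T(\omega)=\frac1T\int_0^T\mb 1\{\omega_t=i,\ \omega_{t+h}=j\}\,dt
\]
is bounded and continuous on $\mf M$. Its first two moments under $\mb P^N_k$ are integrals of products of values of $p^N$. Let $N\to\infty$ and then $T\to\infty$. By Proposition \ref{p1}, these moments tend to $q$ and $q^2$, where $q=\pi(k,i)p_h(i,j)$. For the second moment we used that $\pi(j,i)=\pi(k,i)$ whenever $q>0$. Thus, in the Skorohod representation,
\[
\lim_{T\to\infty}\lim_{N\to\infty}\bb E\big[(\Phi_T(Y^N)-q)^2\big]=0\;.
\]
The same computation shows that $\Phi_T(Y)\to\tilde\nu(i)\tilde p_h(i,j)$ in $L^2$. Since $(m^N,Y^N)$ converges in law to $(m,Y)$, the families
\[
\big(m,(\pi(k,i)p_h(i,j))_{i,j,h}\big)\quad\text{and}\quad\big(m,(\tilde\nu(i)\tilde p_h(i,j))_{i,j,h}\big)
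\]
have the same law. Summing over $j$ shows that a.s.\ $\pi(k,i)>0$ for all $i$. Dividing by this sum, we obtain
\begin{equation}\label{same}
(m,p)\ \text{ has the same law as }\ (m,\tilde p)\;.
\end{equation}
By Proposition \ref{p1}, $R$ is finite, it is positive off the diagonal, and its law is determined by that of $(m,\tilde p)$.
\end{proof}

\begin{remark}\label{rall}
{\rm The limit $R$ is exchangeable. Conversely, let $R$ be any exchangeable random resistance metric on $\bb N$, and let $c_M$ realize it on $\{1,\dots,M\}$. Join $i$ to $j$ by $\lceil s\,c_M(i,j)\rceil$ disjoint paths of length $s$, and attach to each $i$ a clique with $Q$ vertices. Take $r_N=1$. As $Q\to\infty$, the measure $\mu_N$ gives mass $1/M+o(1)$ to each clique, and the resistances within a clique vanish. Letting $Q$, then $s$, then $M$ tend to infinity produces random graphs for which $\mb R^N$ converges in law to $R$.}
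\end{remark}

\section{$K$-processes}
\label{sec5}

We prove Theorem \ref{t2} and then compare it with \cite{JLT}. In the next two proofs all conductances are multiplied by $r_N$, so that we may take $r_N=1$.

\begin{lemma}\label{lstar}
If \eqref{K1} holds and $\rho_N(y_1)$ is tight, then $R_N(y_1,y_2)-\rho_N(y_1)-\rho_N(y_2)\to0$ in probability.
\end{lemma}

\begin{proof}
We drop the index $N$. Let $\med f$ denote a median of $f$ under $\mu$. The supremum below is over $f$ and over its medians:
\begin{equation}\label{rhomed}
\rho(x)=\sup\{[f(x)-\med f]^2:\mc E(f)\le1\}\;.
\end{equation}
Indeed, if $f(x)>\med f$, take $A=\{f\le\med f\}$ in the definition of $\rho(x)$, and argue symmetrically if $f(x)<\med f$. Conversely, if $\mu(A)\ge1/2$, then $0$ is a median of the equilibrium potential which equals $1$ at $x$ and $0$ on $A$.

Let $\mc E(f)\le1$. The sets $\{f\ge\med f+\delta\}$ and $\{f\le\med f\}$ are at resistance at least $\delta^2$ from each other, and likewise for $-f$. Therefore
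\[
\mu\big\{|f-\med f|^2>\Theta(\epsilon)\big\}\le2\epsilon\;.
\]
Fix $K$, let $S=\{x:\rho(x)\le K\}$, and let $\mu_S=\mu(\,\cdot\,|S)$. Suppose that $\mu(S)\ge1/2$. The last bound and \eqref{rhomed} give, for all $f$,
\begin{equation}\label{conc}
\int(f-\med f)^2\,d\mu_S\le\eta^2\,\mc E(f)\;,\qquad\eta^2:=\Theta(\epsilon)+4\epsilon K\;.
\end{equation}

Let $g_x$ be the function such that $\mu_S(g_x)=0$ and $\mc E(g_x,f)=f(x)-\mu_S(f)$ for all $f$. Then
\[
R(x,y)=\mc E(g_x-g_y)=\mc E(g_x)+\mc E(g_y)-2g_x(y)\;.
\]
By \eqref{rhomed} and \eqref{conc}, $|\mc E(g_x)^{1/2}-\rho(x)^{1/2}|\le\eta$. By \eqref{conc} again, $\int g_x^2\,d\mu_S\le\eta^2\mc E(g_x)$. Hence
\[
\iint|R(x,y)-\rho(x)-\rho(y)|\,\mu_S(dx)\mu_S(dy)\le\eta\,(6\sqrt K+4\eta)\;.
\]
Let $N\to\infty$, then $\epsilon\to0$, and then $K\to\infty$. By tightness, $\mu(S)\to1$ in probability in this limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
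Assume \eqref{K1} and \eqref{K2}. By Lemma \ref{lstar}, $\mb R^N$ converges in law to the array $R(i,j)=\rho_i+\rho_j$, $i\ne j$. As $(\rho_i)$ is exchangeable, $\sum1/\rho_i=\infty$ a.s. Theorem \ref{t1} and \eqref{star} give the convergence to the $K$-process.

Conversely, assume that the limit is a $K$-process with parameter $(Z,u)$. By Theorem \ref{t1}, $\mb R^N$ converges in law to some $R$, and \eqref{same} holds. By Proposition \ref{p1}(b), $(Z_iu_i)$ is proportional to $m$. By Proposition \ref{p1}(a) and \eqref{star}, it follows that $R(i,j)=\rho_i+\rho_j$ for some $\rho_i\in(0,\infty)$. Let
\[
\hat\rho_i=\tfrac12\big[\mb R^N(i,i+1)+\mb R^N(i,i+2)-\mb R^N(i+1,i+2)\big]\;.
\]
Then $(\hat\rho_i)$ converges in law to $(\rho_i)$, and $\mb R^N(i,j)-\hat\rho_i-\hat\rho_j\to0$ in probability for $i\ne j$.

Let $A,B$ attain $\Theta_N(\epsilon)$. We may assume that they are disjoint. Fix $M$ and $K$, and set
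\[
I=\{i\le M:y_i\in A,\ \hat\rho_i\le K\}\;,\qquad J=\{i\le M:y_i\in B,\ \hat\rho_i\le K\}\;.
\]
By Chebyshev's inequality, $A$ and $B$ each contain at least $\epsilon M/2$ of the first $M$ sampled points, except with probability $O(1/(\epsilon M))$. By Markov's inequality, $\hat\rho_i>K$ for at most $\epsilon M/4$ indices $i\le M$, except with probability at most $4\epsilon^{-1}\bb P[\rho_1\ge K]+o(1)$. Outside these events, $|I|,|J|\ge\epsilon M/4$.

Let $\varphi=\mb 1_I/|I|-\mb 1_J/|J|$. The equilibrium potential $f$ between $A$ and $B$ satisfies $\sum\varphi_if(y_i)=1$. Therefore
\[
R_N(A,B)\le\max_f\frac{[\sum_i\varphi_if(y_i)]^2}{\mc E(f)}=-\frac12\sum_{i,j}\varphi_i\varphi_j\mb R^N(i,j)=\sum_i\varphi_i^2\hat\rho_i+o(1)\le\frac{8K}{\epsilon M}+o(1)\;.
\]
Letting $N$, then $M$, then $K$ tend to infinity proves \eqref{K1}.

If $\rho_N(x)>K$, then $R_N(x,y)>K$ for all $y$ in a set of measure at least $1/2$. So $\bb P[\rho_N(y_1)>K]\le2\,\bb P[\mb R^N(1,2)>K]$, and $\rho_N(y_1)$ is tight. By Lemma \ref{lstar}, $\rho_N(y_i)-\hat\rho_i\to0$ in probability, which gives \eqref{K2}.
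\end{proof}

In \cite{JLT} the vertices are ranked by depth, with ties broken at random. Call this ranking $\hat x_1,\hat x_2,\dots$. It is a uniform enumeration of $V_N$, independent of the ranked depths. Let $\nu_N$ be the stationary measure of $X^N$, and let $\tmix$ be the mixing time of the lazy simple random walk. Let $H_x$ be the time at which that walk hits $x$, and let $\mf x$ be a uniform vertex. The first three hypotheses of \cite{JLT} are, for some $\ell_N$ and some $T_N\to\infty$,
\begin{gather}
\lim_{J\to\infty}\limsup_{N\to\infty}\bb E\big[\nu_N\{\hat x_j:j>J\}\big]=0\;,\label{B0}\tag{\bf B0}\\
\bb E\big[\,|B(\mf x,2\ell_N)|/n\,\big]\to0\;,\label{B1}\tag{\bf B1}\\
\bb E\Big[\max_{z\notin B(\mf x,\ell_N)}P_z[H_{\mf x}\le T_N\tmix]\Big]\to0\;.\label{B2}\tag{\bf B2}
\end{gather}
Let $v(x)$ be the probability that the simple random walk from $x$ leaves the ball $B(x,\ell_N)$ before it returns to $x$.

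\begin{proposition}\label{pJLT}
{\rm (a)} Assume \eqref{B0}. Suppose that, for some positive functions $d_N,r_N$ of $G_N$,
\[
\big(\deg(\hat x_i)/d_N,\ R_N(\hat x_i,\hat x_j)/r_N\big)_{i,j}
\]
converges in law to $(D_i,R(i,j))_{i,j}$, with $D_i$ and $R(i,j)$, $i\ne j$, in $(0,\infty)$. Then $(W_{\hat x_i}/b_n)_i$ converges to a copy $w$ of $m$ which is independent of $(D,R)$. Jointly, the walk labelled by $\hat x$ and sped up by $b_nd_Nr_N$ converges to the $((w_iD_i)_i,R)$-chain.

{\rm (b)} Under \eqref{B1} and \eqref{B2}, for independent uniform vertices $\mf x,\mf y$, in probability,
\[
R_N(\mf x,\mf y)=(1+o(1))\Big[\frac1{\deg(\mf x)v(\mf x)}+\frac1{\deg(\mf y)v(\mf y)}\Big]\;.
\]
\end{proposition}

\begin{proof}
(a) The ranked depths converge in $\ell^1$ by Lemma \ref{lP}, applied to a regular graph. So the masses $W_{\hat x_i}\deg(\hat x_i)/(b_nd_N)$ converge coordinatewise to $w_iD_i$. By \eqref{B0}, for large $J$ their sum over $i>J$ is, with high probability, a small fraction of their sum over $i\le J$. Hence the total mass is tight, the tails are uniformly small, and the convergence holds in $\ell^1$. Apply Proposition \ref{p2} as before.

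(b) Write $\ell=\ell_N$. Let $f$ be the equilibrium potential with $f(\mf x)=1$ and $f(\mf y)=0$, and let $I=1/R_N(\mf x,\mf y)$. Let $\zeta$ be the point at which the walk from $\mf x$ exits $B(\mf x,\ell)$. With high probability $\mf y\notin B(\mf x,\ell)$. Then $Lf=I\mb 1_{\mf x}$ in that ball, and the walk visits $\mf x$ on average $1/v(\mf x)$ times before it exits. Thus
\[
1-E_{\mf x}f(\zeta)=\frac I{\deg(\mf x)v(\mf x)}\;\cdot
\]

Any two points of a ball of radius $\ell$ are within distance $2\ell$, so $\max_z|B(z,\ell)|^2\le\sum_w|B(w,2\ell)|$. Given $G_N$, the points $\zeta$ and $\mf y$ are independent. Hence \eqref{B1} implies that $\zeta\notin B(\mf y,\ell)$ with high probability.

Let $\bar f$ be the mean of $f$ under the stationary measure of the simple random walk. Optional stopping at time $T_N\tmix\wedge H_{\mf x}\wedge H_{\mf y}$ and \eqref{B2} show that $f=\bar f+o(1)$, uniformly outside the two balls. So $1-\bar f=I/(\deg(\mf x)v(\mf x))+o(1)$. By symmetry, $\bar f=I/(\deg(\mf y)v(\mf y))+o(1)$. Add the two identities.
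\end{proof}

If $\deg$ and $v$ take common values at typical vertices, choose $d_N=\deg$ and $r_N=1/(v\deg)$. This gives \cite[Theorem 2.1]{JLT}. If $(\deg(\hat x_i),v(\hat x_i))_i$ converges in law to $(D_i,E_i)_i$ with $E_i>0$, choose $d_N=r_N=1$. This gives \cite[Theorem 2.2]{JLT}, with neither independence nor a moment condition.

The mixing hypothesis is not necessary. Attach a path of length $n^{2/3}$ to a three-dimensional torus with $n$ vertices. The resistances between typical vertices are unchanged, and hence so is the limit. But $\tmix$ is now at least of order $n^{4/3}$, while hitting times between typical vertices are of order $n$. So \eqref{B1} and \eqref{B2} cannot both hold.

\section{Transitive graphs}
\label{sec6}

This section contains the proof of Theorem \ref{t3}. Scalar products are taken with respect to the uniform probability measure. Let $\phi_k$ be real orthonormal eigenfunctions of $L$, with $\phi_0=1$, and set
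\[
\sigma=\sum_{k\ge1}\frac1{\lambda_k}\;,\qquad\theta_k=\frac1{\sigma\lambda_k}\;,\qquad\Gamma(x,y)=\sum_{k\ge1}\theta_k\phi_k(x)\phi_k(y)\;.
\]
Then $\sum\theta_k=1$ and $\theta_1=\trel/\thit$. Since $a_N=\Delta b_n$, the scale $\beta_N$ corresponds to $r_N=\sigma/n$. By transitivity $\Gamma(x,x)=1$, and so
\begin{equation}\label{RG}
R_N(x,y)/r_N=2-2\Gamma(x,y)\in[0,4]\;.
\end{equation}
By orthonormality, for $M\ge0$,
\begin{equation}\label{HS}
\bb E\Big[\Big(\sum_{k>M}\theta_k\phi_k(y_1)\phi_k(y_2)\Big)^2\Big]=\sum_{k>M}\theta_k^2\le\theta_{M+1}\le\frac1{M+1}\;\cdot
\end{equation}
Since $\sum\lambda_k=n\Delta$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{sigma}
\sigma\ge\frac{(n-1)^2}{n\Delta}\ge\frac n{4\Delta}\;\cdot
\end{equation}

Suppose that $\lambda_M<\lambda_{M+1}$. The complex span $\mc V$ of $\phi_1,\dots,\phi_M$ is then invariant under automorphisms. For any orthonormal basis $f_1,\dots,f_M$ of $\mc V$ and every vertex $x$,
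\begin{equation}\label{pt}
\sum_{j\le M}|f_j(x)|^2=M\;,\qquad\sum_{y\sim x}\sum_{j\le M}|f_j(x)-f_j(y)|^2=2\sum_{j\le M}\lambda_j\;.
\end{equation}
Indeed, the left sides do not depend on $x$, and the right sides are their averages. Apply this to the first eigenspace. The map $(f_j)_{j\le M}$ has squared increments at most $2M\lambda_1$ along edges, and its mean squared increment between two uniform vertices is $2M$. This yields the classical bound
\begin{equation}\label{gap}
\lambda_1\ge\diam(G_N)^{-2}\;.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t3}{\rm (a)}]
If $\theta_1\to0$, then \eqref{RG} and \eqref{HS} give $\mb R^N(i,j)\to2$ in probability for $i\ne j$. Theorem \ref{t1} and \eqref{star} apply.

Conversely, suppose that the model converges to a $K$-process in a scale $a_Nr'_N$. As seen in the proof of Theorem \ref{t2}, the array $R_N(y_i,y_j)/r'_N$ converges in law to $\rho_i+\rho_j>0$. By \eqref{RG}, $r'_N=O(r_N)$. Hence the bounded variable
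\[
\Gamma(y_1,y_2)+\Gamma(y_3,y_4)-\Gamma(y_1,y_3)-\Gamma(y_2,y_4)
\]
tends to $0$ in probability. Its four terms are orthogonal, so its second moment is $4\sum\theta_k^2\ge4\theta_1^2$. Thus $\theta_1\to0$.
\end{proof}

\subsection{Sparse graphs}

We use Jordan's theorem \cite[(36.13)]{CR}: every finite subgroup of $GL_M(\bb C)$ has an abelian subgroup of index at most $J$, where $J$ depends only on $M$.

\begin{proposition}\label{pcirc}
Assume that $n/\Delta\to\infty$ and that $\sigma\lambda_k\to\ell_k\in[1,\infty]$ for every $k\ge1$, with $\ell_1<\infty$. Then $\ell_{2s-1}=\ell_{2s}=s^2\ell_1$ for all $s\ge1$. Moreover, with $U_i$ i.i.d.\ uniform on $[0,1]$, the array $(\Gamma(y_i,y_j))_{i\ne j}$ converges in law to
\[
\Big(\frac2{\ell_1}\sum_{s\ge1}\frac{\cos2\pi s(U_i-U_j)}{s^2}\Big)_{i\ne j}\;.
\]
\end{proposition}

\begin{proof}
By \eqref{sigma}, $\sigma\to\infty$. Since $\ell_k\ge k$, we can fix $M\ge1$ with $\ell_M<\ell_{M+1}\le\infty$. We pass to subsequences freely, since the conclusions do not depend on them. Error terms are uniform over vertices, but may depend on $M$ and on the exponents $k$ below.

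\smallskip\noindent\emph{Step 1: approximate characters.}
Apply Jordan's theorem to the action of the automorphism group on $\mc V$. We obtain a subgroup $\mc A$ of index at most $J$ which acts on $\mc V$ by commuting unitary operators. These commute with $L$. Hence $\mc V$ has an orthonormal basis $f_1,\dots,f_M$ such that
\[
Lf_j=\lambda_jf_j\;,\qquad f_j(ax)=\chi_j(a)f_j(x)\quad(a\in\mc A)\;,
\]
for some characters $\chi_j$ of $\mc A$. The group $\mc A$ has at most $J$ orbits and the graph is connected. Therefore
\begin{equation}\label{osc}
\text{an $\mc A$-invariant function with increments at most $\delta$ on edges has oscillation at most $J\delta$.}
\end{equation}
By \eqref{pt}, the increments of $f_j$ are $O(\sigma^{-1/2})$. Applying \eqref{osc} to $|f_j|$ gives $|f_j|=1+o(1)$.

For $k\in\bb Z^M$, let $f^k=\prod_jf_j^{k_j}$ and $\chi^k=\prod_j\chi_j^{k_j}$. Along a subsequence, each $\chi^k$ is either trivial for all large $N$ or nontrivial for all large $N$. Let $\Lambda\subset\bb Z^M$ be the subgroup of those $k$ for which it is eventually trivial. We have the following dichotomy.
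\begin{itemize}
\item If $k\in\Lambda$, then by \eqref{osc} $f^k$ is within $o(1)$ of a constant of modulus one, which may depend on $N$.
\item If $k-k'\notin\Lambda$, then $f^k$ and $f^{k'}$ are orthogonal for large $N$. In particular, $f^k$ has mean zero if $k\notin\Lambda$.
\end{itemize}

Suppose that $qk\in\Lambda$ for some integer $q\ge1$. Then every value of $f^k$ is close to one of the $q$-th roots of a constant of modulus one. The increments of $f^k$ are $o(1)$ and the graph is connected, so it is the same root at all vertices. Thus $f^k$ does not have mean zero, and $k\in\Lambda$. This shows that $\bb Z^M/\Lambda$ is torsion-free, so it is isomorphic to some $\bb Z^D$. As $f_1$ has mean zero, $D\ge1$.

\smallskip\noindent\emph{Step 2: the energy is quadratic.}
For $y\sim x$, let $\psi_j(x,y)$ be the principal logarithm of $f_j(y)/f_j(x)$. By \eqref{pt}, $\sum_{y\sim x}|\psi_j(x,y)|^2=O(1/\sigma)$. Therefore
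\[
Lf^k(x)=f^k(x)\sum_{y\sim x}\big(1-e^{k\cdot\psi(x,y)}\big)=-f^k(x)\sum_{y\sim x}k\cdot\psi(x,y)+O(1/\sigma)\;.
\]
Taking for $k$ the unit vector $e_j$ shows that $\sum_{y\sim x}\psi_j(x,y)=O(1/\sigma)$. Hence $\|Lf^k\|_\infty=O(1/\sigma)$ for every $k$. Moreover,
\[
\sigma\langle f^k,Lf^k\rangle=\frac\sigma{2n}\sum_x\sum_{y\sim x}|k\cdot\psi(x,y)|^2+o(1)\;.
\]
The first term on the right is a nonnegative quadratic form in $k\in\bb R^M$ with bounded coefficients. Along a subsequence it converges to a form $Q$, and $Q(e_j)=\ell_j$.

If $k\in\Lambda$, then $f^k=c_N+o(1)$ for a constant $c_N$, and $\langle f^k,Lf^k\rangle=\langle f^k-c_N,Lf^k\rangle=o(1/\sigma)$. So $Q$ vanishes on $\Lambda$. Being nonnegative, it descends to a quadratic form on $\bb Z^M/\Lambda$. If $k\notin\Lambda$, then $Q(k)\ge\ell_1$, since $f^k$ has mean zero.

\smallskip\noindent\emph{Step 3: the dimension is one.}
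If $u_1,\dots,u_q$ are orthonormal and have mean zero, then
\[
\sum_i\langle u_i,Lu_i\rangle^{-1}\le\sum_i\langle u_i,L^{-1}u_i\rangle\le\sigma\;.
\]
Apply this to finitely many normalized functions $f^k$, with $k$ in distinct nonzero cosets of $\Lambda$. We obtain $\sum_{k\in\bb Z^D\setminus\{0\}}1/Q(k)\le1$. Since $Q(k)\le C|k|^2$, this forces $D=1$.

\smallskip\noindent\emph{Step 4: the spectrum.}
Let $\iota:\bb Z^M\to\bb Z$ be a surjective homomorphism with kernel $\Lambda$. Then $Q(k)=c\,\iota(k)^2$ for some $c>0$. Choose $k_*$ with $\iota(k_*)=1$, and set $h=f^{k_*}$ and $s_j=\iota(e_j)$. By Step 1,
\[
f_j=c_jh^{s_j}+o(1)\;,\qquad|c_j|=1\;,\qquad\ell_j=cs_j^2\;.
\]
The integers $s_j$ are nonzero and distinct, because $1,f_1,\dots,f_M$ are orthonormal.

If $s\ne0$ is not one of the $s_j$, then $h^s$ is orthogonal to the constants and to $\mc V$. Hence $cs^2\ge\ell_{M+1}$. This has two consequences. First, $\ell_{M+1}<\infty$. Second, the $s_j$ are exactly the nonzero integers $s$ with $cs^2\le\ell_M$. Thus $M$ is even, $\{s_j\}=\{\pm1,\dots,\pm M/2\}$ and $c=\ell_1$.

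The first consequence shows that there is no last finite $\ell_k$. So $M$ can be taken arbitrarily large, and the formula for the $\ell_k$ follows.

Finally, $|h|=1+o(1)$, and $h^s$ has mean zero for $s\ne0$ and large $N$. Therefore $h(y_1)$ converges in law to the uniform distribution on the unit circle. Also
\[
\sum_{k\le M}\theta_k\phi_k(x)\phi_k(y)=\sum_{j\le M}\theta_jf_j(x)\overline{f_j(y)}=\frac2{\ell_1}\sum_{s=1}^{M/2}\frac{\operatorname{Re}\,[h(x)\overline{h(y)}]^s}{s^2}+o(1)\;.
\]
Let $M\to\infty$ and use \eqref{HS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}{\rm (b)}]
Consider a subsequence along which all $\theta_k$ converge, and write $\lim\theta_1=3\kappa/\pi^2$. If $\kappa=0$, then \eqref{circle} holds by part (a). Otherwise Proposition \ref{pcirc} applies. It gives $\sum_k\lim\theta_k=\kappa$, so $\kappa\le1$. Since
\[
\sum_{s\ge1}s^{-2}\cos2\pi su=\frac{\pi^2}6\,[1-6u(1-u)]\;,\quad0\le u\le1\;,
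\]
it also shows, by \eqref{RG}, that $\mb R^N$ converges in law to \eqref{circle}. This array is a.s.\ positive and finite off the diagonal. Its law determines $\kappa$, as the essential infimum of $R(1,2)$ is $2(1-\kappa)$. The first assertions now follow from Theorem \ref{t1}.

Complete graphs aside, any sequence covered by (a) with $n/\Delta\to\infty$, such as the cubic tori, gives $\kappa=0$. The cycle gives $\kappa=1$. For the remaining values, take the torus $\bb Z/N\bb Z\times\bb Z/M\bb Z$ with $M=\lfloor cN/\log N\rfloor$. Let $\gamma_b=2-2\cos(2\pi b/M)$. Summing first over the frequencies of the long side, we get
\[
\sigma=\frac{N^2-1}{12}+(1+o(1))\sum_{b=1}^{M-1}\frac N{\sqrt{\gamma_b(\gamma_b+4)}}\;\sim\;N^2\Big(\frac1{12}+\frac c{2\pi}\Big)\;.
\]
Since $\lambda_1\sim4\pi^2/N^2$, this gives $\kappa=(1+6c/\pi)^{-1}$.
\end{proof}

\subsection{Dense graphs}

\begin{proof}[Proof of Theorem \ref{t3}{\rm (c)}]
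Let $n\le K\Delta$. Pass to a subsequence along which $\lambda_k\to\bar\lambda_k\in[0,\infty]$ for every $k$. Since $\sum_k(\Delta-\lambda_k)^2=n\Delta\le K\Delta^2$, at most $4K$ eigenvalues are smaller than $\Delta/2$. So $\bar\lambda_k$ is finite exactly for $k\le M$, for some finite $M$. If $M=0$, then $\theta_1\to0$ by \eqref{sigma}, and part (a) applies. Assume that $M\ge1$.

The diameter is at most $3n/\Delta\le3K$, so $\bar\lambda_1>0$ by \eqref{gap}. Hence $\sigma\le4K/\lambda_1+2K$ is bounded, and we may assume that $\sigma\to\bar\sigma$. As in \eqref{sigma}, $\sum_{k>M}1/\lambda_k\ge1/2$ for large $N$. Therefore
\[
\kappa:=\bar\sigma^{-1}\sum_{k=1}^M1/\bar\lambda_k\;<\;1\;,\qquad\theta_{M+1}\to0\;.
\]

Let $F=(\phi_1,\dots,\phi_M)$. The pseudometric $\delta(x,y)=|F(x)-F(y)|$ is invariant under automorphisms. By \eqref{pt}, $F$ is bounded and $\sum_{y\sim x}\delta(x,y)^2=O(1)$. Thus all but $O(\sqrt n)$ neighbors of $x$ are within $\delta$-distance $n^{-1/4}$ of $x$. Every $\delta$-ball of this radius therefore contains at least $n/2K$ vertices, and so $2K$ balls of twice this radius cover $V_N$.

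Along a subsequence we obtain a partition $B_1,\dots,B_q$ of $V_N$ such that $F$ converges uniformly on each $B_a$ to a point $z_a$, the points $z_a$ being distinct. For large $N$, automorphisms permute the blocks, and they do so transitively. In particular the blocks have equal size. By \eqref{pt}, each vertex has $O(1)$ neighbors outside its own block.

For $a\ne b$, let $h_N(a,b)$ be $q/n$ times the number of edges between $B_a$ and $B_b$. Along a further subsequence, the permutation group induced on the blocks is constant and $h_N$ converges. The limit is a transitive network $H$ on $\{1,\dots,q\}$, with Laplacian $L_H$.

Let $u$ be a function on $H$, regarded also as a function on $V_N$. Then $\|Lu\|_\infty=O(1)$, and the average of $Lu$ over $B_a$ tends to $L_Hu(a)$. By the min-max principle $\lambda_{q-1}=O(1)$, so $q\le M+1$. On the other hand, $\phi_0,\dots,\phi_M$ converge uniformly to orthonormal functions $\bar\phi_0,\dots,\bar\phi_M$ on $H$, so $q=M+1$. Passing to the limit in $\lambda_k\langle\phi_k,u\rangle=\langle\phi_k,Lu\rangle$ shows that $L_H\bar\phi_k=\bar\lambda_k\bar\phi_k$. As $\bar\lambda_1>0$, the network $H$ is connected.

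By \eqref{RG} and \eqref{HS}, the off-diagonal entries of $\mb R^N$ converge jointly in law to
\[
2-\frac2{\bar\sigma}\sum_{k=1}^M\frac{\bar\phi_k(U_i)\bar\phi_k(U_j)}{\bar\lambda_k}=2(1-\kappa)+\frac q{\bar\sigma}\,R_H(U_i,U_j)\;,
\]
where we used the transitivity of $H$. Multiply the conductances of $H$ by $\bar\sigma/q$ and apply Theorem \ref{t1}.
\end{proof}

Every finite connected transitive graph $H$ occurs, up to a scaling of its conductances. It suffices to take the Cartesian product of $H$ with a large complete graph.

\section{Supercritical percolation on the torus}
\label{sec7}

The proof of Theorem \ref{t4} rests on four known facts, valid for $d\ge2$ and $p>p_c(\bb Z^d)$. Let $\vartheta=\bb P[0\in\mc C]$. Let $\mc C'$ be the largest cluster of a cube of odd side $N$ or $N-1$, which we regard as a subgraph of the torus.

First, $|\mc C'|/N^d\to\vartheta$ in probability; see \cite{Pi} and \cite[Section 7.4]{Gr}.

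Second, there are constants $c_1,c_2>0$ such that, with probability tending to one, every connected $S\subset\mc C'$ with $c_1(\log N)^{d/(d-1)}\le|S|\le|\mc C'|/2$ has at least $c_2|S|^{1-1/d}$ boundary edges in $\mc C'$. This is \cite[Corollary 1.4]{Pe}; see \cite{BM,MR} for earlier versions. Smaller sets have at least one boundary edge, so the Cheeger constant of $\mc C'$ is at least of order $1/N$. Cheeger's inequality then gives, with probability tending to one,
\begin{equation}\label{poinc}
\sum_{z\in\mc C'}[f(z)-\bar f]^2\le CN^2\mc E(f)\quad\text{for all }f\;,
\end{equation}
where $\bar f$ is the average of $f$ over $\mc C'$.

Third, let $S_s$ be the discrete-time simple random walk on $\mc C$ started at $0$. For $\bb P_0$-almost every configuration, it converges under diffusive scaling to a Brownian motion \cite{BB,MP}.

Fourth, let $q_s=P_0[S_s=0]/\deg(0)$. By the local limit theorem \cite[Theorem 1.1]{BH}, there is a constant $c=c(d,p)>0$ such that, $\bb P_0$-a.s.,
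\begin{equation}\label{llt}
s^{d/2}(q_s+q_{s+1})\to2c\;.
\end{equation}
Let $g_t=\sum_{s<t}q_s$. If $d\ge3$, then $g_t$ converges to the resistance from $0$ to infinity, which is finite. If $d=2$, then $g_t\sim c\log t$.

\begin{proof}[Proof of Theorem \ref{t4}]
\emph{Step 1: sampling.}
For fixed $K$, the proportion of vertices of the torus connected to distance $K$ converges in probability to a constant $\vartheta_K$, and $\vartheta_K\downarrow\vartheta$. Together with the first fact, this shows that with high probability $\mc C'\subset V_N$ and $|V_N\setminus\mc C'|=o(N^d)$. It also shows that membership in $V_N$ is approximated in probability by the local event of being connected to distance $K$. Hence
\[
N^{-d}\sum_{x\in V_N}\deg(x)^\alpha\;\to\;\vartheta\,\bb E_0[\deg(0)^\alpha]\quad\text{in probability}\;.
\]

Let $z_1,\dots,z_k$ be independent uniform points of the torus. Fix a small $\delta>0$, and let $Q_i$ be the cube of radius $\delta N$ around $z_i$. Outside an event of probability $O(\delta^d)$, these cubes are at mutual distance greater than $2$. The states of the edges which meet $Q_i$ may then be taken from independent configurations $\omega_1,\dots,\omega_k$ on $\bb Z^d$, with $z_i$ placed at the origin of $\omega_i$.

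Up to a further event of probability $o(1)$, $z_i\in V_N$ if and only if $0\in\mc C(\omega_i)$. Setting $\mu_N=0$ outside $V_N$, we then have
\begin{equation}\label{dens}
N^d\mu_N(z_i)=\frac{\deg_{\omega_i}(0)^\alpha\,\mb 1\{0\in\mc C(\omega_i)\}}{\vartheta\,\bb E_0[\deg(0)^\alpha]}+o(1)\;.
\end{equation}
The product of the left sides over $i$ is the density of $(y_1,\dots,y_k)$ with respect to $(z_1,\dots,z_k)$. It is bounded on the event $|V_N|\ge\vartheta N^d/2$.

\smallskip\noindent\emph{Step 2: resistances.}
Suppose that the coupling succeeds and that $z_1,z_2\in V_N$. Let $f$ be the equilibrium potential on $G_N$ with $f(z_1)=1$ and $f(z_2)=0$, and let $I=\mc E(f)=1/R_N(z_1,z_2)$. We always have $I\le2d$. If $d=2$, the Nash-Williams inequality, applied to concentric squares in $Q_1$, gives $I=O(1/\log N)$. In both cases $N^2I=o(N^d)$. Since $0\le f\le1$ and $|V_N\setminus\mc C'|=o(N^d)$, inequality \eqref{poinc} yields
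\begin{equation}\label{flat}
\sum_{z\in V_N}[f(z)-\bar f]^2=o(N^d)\;.
\end{equation}

Let $t=\lfloor\epsilon N^2\rfloor$. Run the simple random walk from $z_1$, and let $\tau$ be its exit time from $Q_1$. Let $\hat g$ be the expected number of visits to $z_1$ before time $t\wedge\tau$, divided by $\deg(z_1)$. Since $Lf=I\mb 1_{z_1}$ in $Q_1$,
\[
E_{z_1}f(S_{t\wedge\tau})=1-I\hat g\;.
\]
By the strong Markov property at $\tau$, applied in $\omega_1$,
\[
(1-P_{z_1}[\tau\le t])\,g_t(\omega_1)\le\hat g\le g_t(\omega_1)\;.
\]
By reversibility, $\sum_zP_{z_1}[S_t=z,\tau>t]^2/\deg(z)\le q_{2t}(\omega_1)$. The Cauchy--Schwarz inequality thus gives
\[
\big|E_{z_1}f(S_{t\wedge\tau})-\bar f\big|\le P_{z_1}[\tau\le t]+\Big(2d\,q_{2t}(\omega_1)\sum_{z\in V_N}[f(z)-\bar f]^2\Big)^{1/2}\;.
\]

As $N\to\infty$, the last term vanishes by \eqref{llt} and \eqref{flat}. By the invariance principle, $P_{z_1}[\tau\le t]$ vanishes as $N\to\infty$ and then $\epsilon\to0$. Since $I\hat g\le1$, we obtain $1-\bar f=Ig_t(\omega_1)+o(1)$ in this limit. The same argument applied to $1-f$ at $z_2$ gives $\bar f=Ig_t(\omega_2)+o(1)$. Adding the two identities,
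\[
R_N(z_1,z_2)=(1+o(1))\,[\,g_t(\omega_1)+g_t(\omega_2)\,]\;.
\]

For each fixed $\epsilon$, $g_t(\omega_i)/r_N$ converges to a limit $\rho(\omega_i)$ which does not depend on $\epsilon$. This limit is the resistance from $0$ to infinity if $d\ge3$, and it is $2c$ if $d=2$. The argument applies to every pair $z_i,z_j$. Using \eqref{dens} and letting $\delta\to0$, we conclude that $\mb R^N$ converges in law to the array $\rho_i+\rho_j$, with $(\rho_i)$ as in the statement. Theorem \ref{t1} and \eqref{star} complete the proof.
\end{proof}

The degrees are bounded here, so \eqref{B0} holds. By Proposition \ref{pJLT}(a), the same proof gives convergence to a $K$-process when the vertices are ranked by depth. The pairs $(D_i,\rho_i)$ are then i.i.d., with the law of $(\deg(0),\rho(\omega))$ under $\bb P_0$.

\end{document}
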